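\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}\newcommand{\fc}{\mathfrak c}
\newcommand{\osp}{\mathfrak{osp}}\newcommand{\fgl}{\mathfrak{gl}}\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cO}{\mathcal O}\newcommand{\be}{\mathbf e}
\newcommand{\ga}{\alpha}\newcommand{\gb}{\beta}\newcommand{\gc}{\gamma}\newcommand{\gd}{\delta}
\newcommand{\gep}{\epsilon}\newcommand{\gl}{\lambda}\newcommand{\gk}{\kappa}\newcommand{\gs}{\sigma}
\newcommand{\hf}{\tfrac12}\newcommand{\up}{^{\uparrow}}\newcommand{\dn}{^{\downarrow}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\slp}{sl}
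\DeclareMathOperator{\codim}{codim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Homomorphisms between Verma modules for orthosymplectic Lie superalgebras.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when there is a non-zero homomorphism between two Verma modules for $\osp(M|2n)$. The answer, Theorem \ref{main}, holds for every Borel subalgebra and all highest weights, with no assumption of integrality, regularity or typicality. It is the analog for these algebras of the theorem of Verma and Bernstein--Gelfand--Gelfand: the two highest weights must become comparable in the Bruhat order after each is shifted by half the sum of a set of orthogonal isotropic roots. The proof takes place in the quotient of category $\cO$ by the modules of codimension at least two.
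\end{abstract}

\noindent
\ref{s1} Maps between Verma modules and the main result.\\
\ref{s2} Category $\cO$ in codimension one.\\
\ref{s3} Modules attached to orthogonal sets of isotropic roots.\\
\ref{s4} Construction of highest weight vectors.\\
\ref{s5} The Bruhat order on sets of letters.\\
\ref{s6} Necessity of the condition.\\
\ref{s7} Consequences and examples.

\section{Maps between Verma modules and the main result.}\label{s1}

Let $\fg=\osp(M|2n)$ over $\C$, where $M=2m$ or $2m+1$ and $m,n\ge1$. The dual of a Cartan subalgebra $\fh$ has an orthogonal basis $\gep_1,\dots,\gep_m,\gd_1,\dots,\gd_n$ with $(\gd_j,\gd_j)=1=-(\gep_i,\gep_i)$. We write $\Delta=\Delta_0\cup\Delta_1$ for the set of roots. The isotropic roots are $\pm\gep_i\pm\gd_j$. Fix any Borel subalgebra $\fb\supset\fh$, with positive roots $\Delta^+$ and $\rho=\rho_0-\rho_1$. We denote by $M(\gl)$ the Verma module with highest weight $\gl-\rho$. Homomorphisms of both parities are allowed.

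An even root $\ga$ is {\it integral} for $\gl$ if $(\gl+\rho_1,\ga^\vee)\in\Z$. This depends only on the coset $\gl+\Z\Delta$. The {\it Bruhat order} $\le$ attached to this coset is generated by the relations
\[ s_\ga\nu\le\nu\qquad\mbox{for $\ga\in\Delta_0^+$ integral and }(\nu,\ga^\vee)\in\R_{\ge0}.\]
An {\it orthogonal set} is a possibly empty set $S$ of pairwise orthogonal isotropic roots, no two of which are proportional. We put
\[\gs(S)=\hf\sum_{\gc\in S}\gc.\]

\begin{theorem}\label{main}
Let $\gl,\mu\in\fh^*$. Then $\Hom_\fg(M(\mu),M(\gl))\ne0$ if and only if $\gl-\mu\in\Z\Delta$ and there are orthogonal sets $S,S'\subseteq\Delta^+$ such that
\begin{equation}\label{crit}
(\gl,S)=0,\qquad(\mu,S')=0,\qquad \mu+\gs(S')\le\gl-\gs(S).
\end{equation}
\end{theorem}

For a semisimple Lie algebra there are no isotropic roots, and \eqref{crit} is the criterion of Verma \cite{V} and Bernstein--Gelfand--Gelfand \cite{BGG}. There the map attached to one reflection is given by a \v Sapovalov element \cite{Sh}. These maps are injective, so they can be composed freely. For a superalgebra a composite of such maps is often zero, and a chain of them joining $\mu$ to $\gl$ does not imply that a non-zero map exists, see Example \ref{ex1}.

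Most earlier work in the super case concerns one root at a time. \v Sapovalov elements are constructed and studied by Musson in \cite{M1} Chapter 9, \cite{M2} and \cite{M4}. Closed formulas are given for Type A by Musson \cite{M3} and by Liu, Luo and Wang \cite{LLW}, and for certain non-isotropic roots in other types by Sale \cite{Sa}. A density argument shows that the map attached to a single root exists in great generality, see \cite{G2}. Products of \v Sapovalov elements for orthogonal isotropic roots are treated in \cite{M2}. Strongly typical blocks are equivalent to blocks for $\fg_0$ by Gorelik \cite{G1}. Hirota \cite{Hi} describes the maps between Verma modules which have the same character but come from different Borel subalgebras, and notes that the general problem is open. Theorem \ref{main} settles the existence question for the orthosymplectic series, and $\fgl(m|n)$ follows as a Levi subalgebra. We do not compute the dimensions of the Hom spaces, and we do not treat the exceptional superalgebras.

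The half sums in \eqref{crit} can be seen already for $\fgl(1|1)$. If $(\gl,\gc)=0$, the two composition factors of $M(\gl)$ have weights $\gl\pm\gc/2$, and the map $M(\gl-\gc)\to M(\gl)$ passes through the factor of weight $\gl-\gc/2$. In general we cut $M(\gl)$ into pieces with the characters of Musson's modules $M^X(\gl)$ from \cite{M2}. At singular weights these pieces are hard to control. They behave like Verma modules for a Lie algebra once modules of codimension two are neglected, and by Lemma \ref{hartogs} no information about maps between Verma modules is lost in this way. The main tool is a convexity property of an invariant which we call the slope, Proposition \ref{convex}.

Several ingredients come from elsewhere. We use the completion functors of Enright and Deodhar \cite{D}, and Mathieu's twisted localization \cite{Ma}. Reading off growth from the first terms of a character goes back to Joseph \cite{J}. The importance of codimension one for inclusions of classical Verma modules appears in \cite{KMM}. The quotient by all modules of positive codimension is Soergel's, and was studied for $\fgl(m|n)$ in \cite{BG}. The use of a well chosen central character of $\fg_0$ follows \cite{G1}.

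\section{Category $\cO$ in codimension one.}\label{s2}

The main result of this Section is Proposition \ref{convex}. We may assume that $\Delta_0^+$ is the standard positive system. Let $\cO$ be the category of $\fg$-modules whose restrictions lie in the BGG category for $\fg_0$. The weights of each module are assumed to lie in one coset of $\Z\Delta$, and an even root is integral if its coroot takes integer values on them. The constructions below apply also to $\fg_0$ and to Levi subalgebras of $\fg$, and they commute with restriction to $\fg_0$. The $\fg_0$-Verma module with highest weight $\eta-\rho_0$ is denoted by $M_0(\eta)$.

\subsection{Rank and slope.}
For $N\in\cO$ set $\codim N=\dim\fn_0^--\operatorname{GKdim}N$ and
\[\chi(N)=\ch N\prod_{\ga\in\Delta_0^+}(e^{\ga/2}-e^{-\ga/2})=\sum_\eta n_\eta e^\eta,\qquad \rk N=\sum_\eta n_\eta,\qquad c_1(N)=\sum_\eta n_\eta\eta.\]
The sums are finite, and $\rk N$ is the rank of $N$ over $U(\fn_0^-)$. If $x\in\fh$ is real, regular and dominant, the character of $N$ evaluated at $tx$ has a pole of order $\operatorname{GKdim}N$ at $t=0$, with positive leading coefficient. Hence for $\rk N=0$ we have $c_1(N)(x)\ge0$, and
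\begin{equation}\label{c1}
c_1(N)=0\quad\mbox{if and only if}\quad\codim N\ge2.
\end{equation}
Let $\ga$ be a simple root of $\Delta_0^+$. We say that $N$ is {\it $\ga$-finite} if $e_{-\ga}$ acts locally nilpotently. Then $s_\ga\chi(N)=-\chi(N)$, so $\rk N=0$ and $c_1(N)\in\R_{\ge0}\ga$.

Let $\cO_i$ be the quotient of $\cO$ by the Serre subcategory of modules of codimension at least $i$. We write $\approx$ for isomorphism in $\cO_2$. A module is {\it torsion free} if it has no non-zero submodule of rank zero, and {\it critical} if in addition it is simple in $\cO_1$. An object of $\cO_2$ has these properties if it is represented by such a module. The {\it slope} of a module of positive rank is
\[\slp(N)=c_1(N)/\rk N.\]

\begin{lemma}\label{hartogs}
Every morphism $M(\mu)\to M(\gl)$ in $\cO_2$ comes from a homomorphism in $\cO$.
\end{lemma}
\begin{proof}
Since $M(\gl)$ is torsion free, it is enough to split any extension $0\to M(\gl)\to X\to Z\to0$ with $\codim Z\ge2$. The algebra $U=U(\fn_0^-)$ is Cohen--Macaulay, so $\Ext^1_U(Z,U)=0$, see \cite{Bj} Chapter 2. As $M(\gl)$ is free over $U$, the extension splits over $U$. The complement consists of the $U$-torsion elements of $X$, and these form a $\fg$-submodule.
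\end{proof}

\subsection{Moves.}
Let $\ga$ be a simple root of $\Delta_0^+$, and suppose $f=e_{-\ga}$ acts injectively on $N$.

Assume first that $\ga$ is integral. Over the corresponding $\fsl(2)$, the module $N$ is a direct sum of Verma modules and self-dual projective modules. Let $N\up$ be the submodule of $N[f^{-1}]$ on which $e_\ga$ is locally nilpotent, and let $N\dn$ be the smallest submodule of $N$ with $\ga$-finite quotient. These operations replace each Verma summand by the dominant, respectively the antidominant, Verma module in its block, and they fix the other summands. Thus $N\dn\subseteq N\subseteq N\up$, the quotient $N\up/N\dn$ is $\ga$-finite, and
\begin{equation}\label{refl}
\chi(N\up)=s_\ga\chi(N\dn),\qquad (N\dn)\up=N\up,\qquad (N\up)\dn=N\dn.
\end{equation}
Both functors preserve torsion freeness. They descend to torsion free objects of $\cO_2$. Indeed if $N_1\subseteq N$ and $\codim N/N_1\ge2$, then $c_1(N\up/N_1\up)$ and $c_1(N\dn/N_1\dn)$ are non-negative multiples of $\ga$ which are interchanged by $s_\ga$, so both vanish.

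We call $N$ {\it $\ga$-dominant} if $N\approx N\up$, and then put $r_\ga N=N\dn$. We call $N$ {\it $\ga$-antidominant} if $N\approx N\dn$, and then put $r_\ga N=N\up$. In other cases $r_\ga N$ is undefined.

Next assume that $\ga^\vee$ takes values in $x+\Z$ on the weights of $N$, with $x\notin\Z$. Then $N$ is a sum of simple Verma modules for $\fsl(2)$. Let $r_\ga N$ be the submodule of the twisted localization $f^xN[f^{-1}]$ on which $e_\ga$ is locally nilpotent, see \cite{Ma}. Computing with $\fsl(2)$ shows that $r_\ga$ is exact, that $r_\ga r_\ga N=N$, and that $\chi(r_\ga N)=s_\ga\chi(N)$. So $r_\ga$ is an equivalence which preserves codimension.

Finally if $M$ is even, we can twist by the automorphism $\tau$ of $\fg$ which changes the sign of $\gep_m$. We call this operation and the $r_\ga$ {\it moves}. Each move is its own inverse in $\cO_2$, and acts on slopes by the corresponding reflection. These reflections generate the group $\widehat W$ of signed permutations of the $\gep_i$ and of the $\gd_j$.

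\begin{lemma}\label{exact}
Let $0\to N_1\to N\to N_2\to0$ be an exact sequence of torsion free objects of $\cO_2$. If $N_1$ and $N_2$ are both $\ga$-dominant, or both $\ga$-antidominant, then so is $N$, and $r_\ga$ preserves exactness.
\end{lemma}
\begin{proof}
The first statement holds because $N\mapsto N\up$ is left exact and $N\mapsto N/N\dn$ is right exact. After applying $r_\ga$ the sequence is exact in $\cO_1$. It can fail to be exact only on the right in the case of $\uparrow$, and only in the middle in the case of $\downarrow$. Since $c_1$ is still additive, \eqref{c1} applies.
\end{proof}

Let $R=\C[t]_{(t)}$. A {\it deformation} of $N$ is a $\fg\otimes R$-module $N_R$ reducing to $N$ modulo $t$, whose weight spaces are free of finite rank over $R$, and whose weights are those of $N$ shifted by $t\xi$. Here we require $(\xi,\gb)\ne0$ for all even roots $\gb$. The next Lemma lets us keep track of whole characters.

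\begin{lemma}\label{flat}
Let $N$ be torsion free with a deformation, and let $\ga$ be simple in $\Delta_0^+$. There is a torsion free module $N^\ga$ with a deformation, such that
\begin{itemize}
\item[{\rm(a)}] $\chi(N^\ga)=s_\ga\chi(N)$.
\item[{\rm(b)}] $N\dn\subseteq N^\ga\subseteq N\up$ if $\ga$ is integral, and $N^\ga\approx r_\ga N$ whenever $r_\ga N$ is defined.
\item[{\rm(c)}] The construction commutes with parabolic induction from a Levi subalgebra having $\ga$ as a root.
\item[{\rm(d)}] If $\ga$ or $\ga/2$ is a simple root of $\fb$, then $M(\gl)^\ga\cong M(s_\ga\gl)$.
\end{itemize}
\end{lemma}
\begin{proof}
Take $x$ as above, with $x=0$ if $\ga$ is integral, and put $y=x+t(\xi,\ga^\vee)$. Let $N_R^\ga$ be the submodule of $f^yN_R[f^{-1}]$ on which $e_\ga$ is locally nilpotent, and let $N^\ga$ be its reduction modulo $t$. Over $\C(t)$ the root $\ga$ is not integral, and this gives (a). The submodule $N_R^\ga$ is saturated over $R$, so $N^\ga$ embeds in $f^xN[f^{-1}]$. If $\ga$ is not integral we get $N^\ga=r_\ga N$. Otherwise $N^\ga\subseteq N\up$, and the quotient is $\ga$-finite by (a). Now (b) follows by comparing slopes. Part (c) holds since localization commutes with parabolic induction and the characters of the two sides agree. By (c) it suffices to prove (d) for $\fsl(2)$ and $\osp(1|2)$. There Verma modules are critical, so the non-zero map $M(s_\ga\gl)\to M(\gl)^\ga$ is injective. By (a) it is bijective.
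\end{proof}

Identify the Grothendieck group of $\cO$ with its image under $\chi$. By \eqref{refl} and the discussion of non-integral moves, this group and the subgroup spanned by modules of rank zero are stable under $\widehat W$. An integral simple reflection fixes the class of a module in $\cO_1$, and the other generators act by equivalences. Therefore $\widehat W$ permutes the simple modules $L$ of positive rank, and
\begin{equation}\label{Wmult}
[M(w\gl):wL]=[M(\gl):L]\qquad(w\in\widehat W).
\end{equation}

\subsection{Convexity of the slope.}
Given a coset of weights, divide the $\gep_i$ into {\it sectors}: two of them lie in the same sector if the corresponding coordinates agree up to sign and modulo $\Z$. Divide the $\gd_j$ in the same way. Each integral root is supported in one sector, and the Bruhat order is the product of its restrictions to the sectors. Moves carry sectors to sectors. We write $\nu^\Psi$ for the part of $\nu$ in the sector $\Psi$, and $\|\cdot\|$ for the Hermitian norm in which the $\gep_i,\gd_j$ are orthonormal.

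\begin{proposition}\label{convex}
Let $N$ be critical with socle $L$, and let $\Psi$ be a sector.
\begin{itemize}
\item[{\rm(a)}] We have $\|\slp(N)^\Psi\|\le\|\slp(L)^\Psi\|$. If equality holds we call $N$ {\rm $\Psi$-extremal}.
\item[{\rm(b)}] Let $N$ be $\Psi$-extremal, and let $\ga$ be an integral simple root supported in $\Psi$. Then $N$ is $\ga$-dominant if $(\slp N,\ga^\vee)\ge0$, and $\ga$-antidominant if $(\slp N,\ga^\vee)\le0$.
\item[{\rm(c)}] If $N'\to N$ is a non-zero morphism in $\cO_2$ between $\Psi$-extremal objects, then $\slp(N')^\Psi\le\slp(N)^\Psi$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\ga$ be integral and simple. The slope of $N$ lies on the segment joining $\slp(N\dn)$ to $\slp(N\up)=s_\ga\slp(N\dn)$. Hence
\begin{equation}\label{norm}
\|\slp(N)^\Psi\|\le\|\slp(N\dn)^\Psi\|.
\end{equation}
If $\ga$ is supported in $\Psi$, equality holds only when $N\approx N\dn$ or $N\approx N\up$.

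We claim that if $N\not\approx L$, then after some non-integral moves there is such an $\ga$ with $N\dn\not\approx N$. Replacing $N$ by a submodule $\approx N$, we may assume that it has a simple quotient $L'$ of codimension one. Let $\eta-\rho_0$ be the highest weight of a simple $\fg_0$-submodule of $L'$. There is a positive integral root $\gb$ with $(\eta,\gb^\vee)>0$. If $\gb$ is not simple, choose a simple $\ga$ with $(\gb,\ga^\vee)>0$. If $\ga$ is integral, one of $\ga$, $s_\ga\gb$ can replace $\gb$. If not, the move $r_\ga$ replaces $\eta,\gb$ by $s_\ga\eta,s_\ga\gb$. So by induction on the height we may assume $\gb$ is simple. Then $L'$ is $\gb$-finite, which proves the claim.

Now (a) follows from \eqref{norm} by induction on the length of $N$ in $\cO_2$, and (b) follows from the case of equality. We prove (c) by the same induction. If $N\approx L$ then $N'\approx L$. Non-integral moves preserve the Bruhat order, so otherwise we may assume $N\dn\not\approx N$. Both ${N'}\dn$ and $N\dn$ are $\Psi$-extremal, and the result holds for them. If $\ga$ is not supported in $\Psi$ we are done. Otherwise put $\nu=\slp(N)^\Psi$ and $\nu'=\slp(N')^\Psi$. By (b) we have $\min(\nu',s_\ga\nu')\le s_\ga\nu<\nu$. The lifting property (\cite{BB} Proposition 2.2.7) gives $\nu'\le\nu$.
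\end{proof}

We say that $N$ is {\it extremal} if it is $\Psi$-extremal for all $\Psi$. For example every $M_0(\eta)$ is extremal, because its socle is a Verma module with a conjugate slope.

\section{Modules attached to orthogonal sets of isotropic roots.}\label{s3}

The main results of this Section are Theorem \ref{types} and Proposition \ref{ends}. All statements have a mirror image, in which the roles of $\gep$ and $\gd$ are interchanged and the bilinear form is negated. The proofs are the same, with $n$ in place of $M/2$.

\subsection{Frames and configurations.}
The weights $\pm\gep_i$ and $\pm\gd_j$ are called {\it letters}, of {\it kind} $\gep$ and $\gd$ respectively. The letters $\gep_i,\gd_j$ are {\it positive}. A {\it frame} is a sequence $\be=(e_1,\dots,e_{m+n})$ containing one letter from each pair $\pm e$. It determines the positive system $\Delta^+(\be)$ in which a root $e-e'$ is positive when $e$ precedes $e'$ in the list
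\begin{equation}\label{line}
e_1,\ \dots,\ e_{m+n},\ -e_{m+n},\ \dots,\ -e_1.
\end{equation}
There is a unique $w_\be\in\widehat W$ such that $w_\be\be$ is a shuffle of $(\gep_1,\dots,\gep_m)$ and $(\gd_1,\dots,\gd_n)$. After applying $\tau$ if necessary, $\Delta^+$ comes from a shuffle, see \cite{M1} Chapter 3. We write $\prec$ for the order \eqref{line} on letters given by this shuffle. Verma modules for the two shuffles having all $\gep_i$ first, or all $\gd_j$ first, are denoted by $M_\gep(\gl)$ and $M_\gd(\gl)$.

Let $S$ be an orthogonal set, whose elements matter here only up to sign, and suppose $(\nu,S)=0$. Set
\[\chi(\nu,S)=e^\nu\prod_{\gc\in\Delta_1^+\setminus\pm S}(e^{\gc/2}+e^{-\gc/2}).\]
Integrality and sectors refer to the weights occurring in this expression. The {\it value} of a letter $e$ is $(\nu,e)$. A letter is {\it paired} if it occurs, up to sign, in a root of $S$. Otherwise it is {\it free}. Let $\Phi$ be the set of roots which are orthogonal to $\nu$, involve only free letters, and are either isotropic or even and integral.

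A {\it configuration} is a triple $\fc=(\nu,S,\Phi^+)$, where $\Phi^+=\Phi\cap\Delta^+(\be)$ for some frame $\be$, and $\Phi^+\supseteq\Phi\cap\Delta_0^+$. For $c\ne0$ the {\it block} of value $c$ is the list of free letters of value $c$, in the order given by $\be$. The block of value $0$ is the list of free letters of value $0$ that belong to $\be$. We call $\fc$ {\it standard} if $\Phi^+=\Phi\cap\Delta^+$, and then we use the order $\prec$ for its blocks.

A frame is {\it adapted} to $\fc$ if it makes $\Phi^+$ positive and each root in $S$ has the form $\pm(e_k-e_{k+1})$. In this case $e_k,e_{k+1}$ have the same value $v$. We call them a {\it pair} and denote them by $[v]$. Adapted frames are obtained by listing blocks and pairs in any order. For an adapted frame $\be$, let $P(\be)$ be the parabolically induced module with
\[\chi(P(\be))=\chi(w_\be\nu,w_\be S).\]
It is induced from a one dimensional module, using the shuffle $w_\be\be$ and the Levi subalgebra with roots $\pm w_\be S$. It has a $\fg_0$-Verma flag. It also has a deformation, since no even root lies in the span of $S$. We describe $P(\be)$ by the word listing the kinds and values of the entries of $\be$.

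\begin{lemma}\label{absorb}
Let all free letters displayed below have value $c$, and keep the rest of the word fixed. There are homomorphisms
\begin{itemize}
\item[{\rm(a)}] $P(\cdots\gd^{b+1}\gep^{a+1}\cdots)\to P(\cdots[c+\hf]\,\gd^b\gep^a\cdots)$,
\item[{\rm(b)}] $P(\cdots\gep^{a+1}\gd^{b+1}\cdots)\to P(\cdots\gep^a\gd^b\,[c-\hf]\cdots)$,
\item[{\rm(c)}] $P(\cdots\gd^b\gep^a\,[c-\hf]\cdots)\to P(\cdots\gd^{b+1}\gep^{a+1}\cdots)$.
\end{itemize}
The last is injective. The cokernels of the first two are filtered by $\ga$-finite modules, for roots $\ga$ of the form $\gd_i-\gd_{i+1}$.
\end{lemma}
\begin{proof}
For $\fgl(1|1)$, the module $P(\gd\gep)$ has submodule $P([c-\hf])$ and quotient $P([c+\hf])$. For $P(\gep\gd)$ the two are interchanged.

For the words $\gd\gep\gd$ and $\gep\gd\gep$, the algebra $U(\fn^-)$ of the Levi subalgebra is $\C\langle f_1,f_2\rangle/(f_1^2,f_2^2)$, and both $f_1v$ and $f_2v$ are highest weight vectors in the Verma module. The submodule generated by either one embeds with codimension one as a vector space in the quotient by the other. This gives inclusions
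\[P(\gd\,[c+\hf])\subset P([c+\hf]\,\gd),\quad P([c-\hf]\,\gd)\subset P(\gd\,[c-\hf]),\quad P(\gep\,[c-\hf])\subset P([c-\hf]\,\gep)\]
with one dimensional cokernels. Induce these maps to $\fg$ and compose.
\end{proof}

\subsection{The critical modules.}
Let $\Lambda\subset\C$ be the union of $\hf\Z_{>0}$ and of one coset from each pair $\pm(s+\Z)$ with $s\notin\hf\Z$. A {\it normal frame} for $\fc$ lists the blocks with values $c\in\Lambda\cup\{0\}$ in order of decreasing real part. For $c\in\Lambda$, the pairs $[c-\hf]$ are placed directly after the possibly empty block of value $c$.

\begin{lemma}\label{topsoc}
Suppose that the values of $\gk$ on the positive letters lie in $\Lambda\cup\{0\}$, that their real parts weakly decrease within each kind, and that the value $0$ does not occur in both kinds. Then in $\cO_1$ the top of $M_\gep(\gk)$ and the socle of $M_\gd(\gk)$ are the same simple module $L$, and $L$ has multiplicity one in both.
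\end{lemma}
\begin{proof}
Let $u\in\widehat W$ negate all $\gd_j$ and fix all $\gep_i$, and put $\gl=u\gk$. No root $\gep_i-\gd_j$ is orthogonal to $\gl$, so $M_\gep(\gl)\cong M_\gd(\gl)$. Let $L'$ be the simple quotient of this module.

The highest weight vector of $M_\gd(\gl)$ generates an antidominant, hence simple, Verma module for $\mathfrak{so}(M)$. That of $M_\gep(\gl)$ generates a simple Verma module for $\mathfrak{sp}(2n)$ or $\osp(1|2n)$, according as $M$ is even or odd. This is seen from the \v Sapovalov determinant, \cite{M1} Chapter 10. Now $L'$ is a quotient of $\bigwedge\fg_1\otimes L_0$ for any simple $\fg_0$-submodule $L_0$. So both tensor factors of $L_0$ have maximal Gelfand--Kirillov dimension, and $\rk L'>0$. It follows that $L'$ is the top of $M_\gep(\gl)$ in $\cO_1$. By Lemma \ref{flat}, $L=uL'$ is the top of $M_\gep(\gk)$ in $\cO_1$. Its multiplicity is one by \eqref{Wmult}.

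Put $L''=(-1)L'$, and let $Q$ be its projective cover. Since $\rk L''>0$, $Q$ is a summand of a module induced from a projective-injective $\fg_0$-module. Induction from $\fg_0$ agrees with coinduction \cite{BF}, so $Q$ is injective. The dual of $Q$ is then projective with the same character. Hence $Q$ is self-dual, and has socle $L''$. By BGG reciprocity \cite{Br} and \eqref{Wmult}, the multiplicity of $M_\gd(\xi)$ in a Verma flag of $Q$ is $[M_\gd(-\xi):L']$. Thus $\xi=-\gl$ is the highest weight that occurs, and $M_\gd(-\gl)\subseteq Q$. So $M_\gd(-\gl)$ has socle $L''$. Since $-u$ changes only the $\gep_i$, Lemma \ref{flat} shows that $M_\gd(\gk)$ has socle $(-u)L''=L$ in $\cO_1$.
\end{proof}

\begin{proposition}\label{critical}
If $\Phi$ has no isotropic roots, then every $P(\be)$ is critical and extremal.
\end{proposition}
\begin{proof}
First let $\be$ be normal, and put $P=P(\be)$. Use Lemma \ref{absorb} to absorb every pair into the preceding block. Odd reflections between letters of different values do not change a Verma module. So we obtain maps
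\[M_\gep(\gk)\longrightarrow P\longrightarrow M_\gd(\gk)\]
with $\gk$ as in Lemma \ref{topsoc}, where the first is onto in $\cO_1$ and the second is injective. Hence in $\cO_1$, the module $P$ has top $L$ and socle $L$, and $L$ occurs once. Thus $P$ is critical.

The image of the first map is the unique critical quotient of $M_\gep(\gk)$. By Lemma \ref{absorb}, its slope has the same $\gep$-coordinates as $\slp(P)$. We pass from $M_\gep(\gk)$ to $M_\gep(\gl)$ by Lemma \ref{flat}, using only roots supported on the $\gd_j$. By part (b) of that Lemma, no step changes the $\gep$-coordinates of the slope of the critical quotient. At the end this quotient is $L'$. The slope of $L=uL'$ has the same $\gep$-coordinates as that of $L'$. Therefore the $\gep$-parts of $\slp(L)$ and of $\nu$ have the same norm.

The action of $\widehat W$ on the Grothendieck group preserves length in $\cO_1$. It also preserves the norm of the $\gep$-part of the slope of a simple module. So both conclusions hold for every adapted frame. The mirror image argument deals with the $\gd$-parts. Finally equality of the total norms forces equality in Proposition \ref{convex} (a) for each sector.
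\end{proof}

\subsection{Modules of a given type.}
A move is {\it admissible} for $\fc$ unless it is $r_\ga$ with $\ga\in\Phi$. The reflection of an admissible move carries $\fc$ to another configuration. An object of $\cO_2$ has {\it type} $\fc$ if for some adapted frame $\be$ it is obtained from $P(\be)$, with its configuration $w_\be\fc$, by admissible moves whose product is $w_\be^{-1}$. For example $M(\gl)$ has the standard type with $\nu=\gl$ and $S=\emptyset$.

An isotropic root $\gc\in\Phi^+$ is {\it simple} if $\gc=e_k-e_{k+1}$ for some adapted frame. This holds if $\gc$ is {\it adjacent}, meaning that it is the difference of consecutive letters of a block. If $\Phi$ has isotropic roots, then it has adjacent ones. We write $\fc_{\pm\gc}$ for the configuration $(\nu\pm\gc/2,\,S\cup\{\gc\})$, with the positive roots inherited from $\Phi^+$.

\begin{theorem}\label{types}
Let $N$ have type $\fc$.
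\begin{itemize}
\item[{\rm(a)}] Any adapted frame can be used in the definition of the type.
\item[{\rm(b)}] Let $\ga\notin\Phi$ be an integral simple root of $\Delta_0^+$. Then $N$ is $\ga$-dominant if $(\nu,\ga^\vee)\ge0$, and $\ga$-antidominant if $(\nu,\ga^\vee)\le0$.
\item[{\rm(c)}] If $\gc\in\Phi^+$ is isotropic and simple, there is an exact sequence $0\to N_{-\gc}\to N\to N_\gc\to0$ in $\cO_2$, where $N_{\pm\gc}$ has type $\fc_{\pm\gc}$.
\item[{\rm(d)}] If $\Phi$ has no isotropic roots, then $N$ is critical and extremal with slope $\nu$.
\item[{\rm(e)}] We have $N\approx X$ for a torsion free module $X$ with $\chi(X)=\chi(\nu,S)$.
\end{itemize}
\end{theorem}
\begin{proof}
We use induction on the number of free letters. If $\Phi$ has isotropic roots, choose a simple one $\gc$ and a frame $\be_0$ exhibiting it. Otherwise let $\be_0$ be any adapted frame.

We first consider the objects obtained from $P(\be_0)$ by admissible moves. If there are no isotropic roots, they satisfy (b) and (d) by Propositions \ref{critical} and \ref{convex}. Otherwise $P(\be_0)$ has a sequence as in (c), induced from $\fgl(1|1)$. Let $\ga$ be as in (b). If $(\nu,\ga^\vee)\ne0$, then
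\[|(\nu,\ga^\vee)|\ge\hf|(\gc,\ga^\vee)|.\]
Indeed the left side lies in $\hf\Z$, and it lies in $\Z$ when the right side is 1. If $(\nu,\ga^\vee)=0$, then $\ga$ involves only paired letters, because an integral root involving one free and one paired letter has $(\nu,\ga^\vee)\in\hf+\Z$. So in this case $(\gc,\ga)=0$. In both cases induction applies to the two ends of the sequence with the same sign. By Lemma \ref{exact}, (b) holds and the sequence persists under the move. Repeating this gives (b), and (c) for $\gc$, for all the objects under consideration.

Next we show that every $P(\be)$ is among these objects. The order of the two letters in a pair affects neither $P(\be)$ nor $w_\be$. Apart from this order, adapted frames correspond to chambers in the convex cone of real linear forms which vanish on $S$ and are positive on $\Phi^+$. Call free letters and pairs the {\it entries} of a frame. Then any two adapted frames are joined by steps $\be\to\be'$ which interchange two neighboring entries or negate the last entry, and which change the sign of no root in $\Phi$.

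For such a step $P(\be)$ and $P(\be')$ are induced from modules $Y$ and $Y'$ over the same Levi subalgebra. Up to a central summand this is $\fgl(k|l)$ with $k,l\le2$, or $\osp(k|2l)$ with $k\le3$, $l\le1$. The module $Y'$ is critical. This is clear if only one kind of letter is involved. Otherwise it follows from Proposition \ref{critical}, after inducing from $\fgl(k|l)$ to $\osp(2k|2l)$ in the first case. The element $w_{\be'}w_\be^{-1}$ is a product of admissible reflections, each of which is $\tau$ or belongs to the Levi subalgebra. Applying Lemma \ref{flat} to $Y$ along this product, we obtain a torsion free module with the character of $Y'$. Its highest weight vector gives a non-zero map from $Y'$, which must be injective, and hence bijective. By Lemma \ref{flat} (b) and (c), the corresponding moves take $P(\be)$ to $P(\be')$.

This proves (a). Since $\gc$ was arbitrary, (b), (c) and (d) follow. Finally (e) follows from Lemma \ref{flat}.
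\end{proof}

Repeated use of (c) gives a filtration of $N$ with critical extremal factors. Their slopes are $\nu+\hf\sum_{\gc\in X}\pm\gc$, for a maximal orthogonal set $X\subseteq\Phi^+$. The top factor has slope $\nu+\gs(X)$ and the bottom factor has slope $\nu-\gs(X)$. We call this a {\it critical filtration}.

\subsection{Configurations with one mixed block.}
Fix $c\in\hf\Z$. Let $\Psi$ be the sector consisting of the free $\gd_j$ with values in $c+\Z$ and the paired $\gd_j$ with values in $c+\hf+\Z$. Write $\eta_j$ for the coefficient of $\gd_j$ in a weight $\eta$. Put $h_j=|\nu_j|+M/2$ if $\gd_j$ is free, and $h_j=|\nu_j|+(M-1)/2$ if it is paired. Set
\[h(\eta)=\sum_{\gd_j\in\Psi}|\eta_j|,\qquad H(\fc)=\sum_{\gd_j\in\Psi}h_j.\]
The function $h$ is constant on each block of category $\cO$ for $\fg_0$. The weights $\eta$ in $\chi(\nu,S)$ satisfy $h(\eta)\le H(\fc)$. If equality holds, then
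\begin{equation}\label{ext}
\eta_j=\pm h_j\quad(\gd_j\in\Psi),\qquad\mbox{with the sign of $\nu_j$ whenever }\nu_j\ne0.
\end{equation}
When $c=0$, a {\it completion} of $\nu$ is a weight $\sum_{\gd_j\in\Psi}\pm\gd_j$ whose signs agree with those of the non-zero $\nu_j$. Let $\nu^+$ and $\nu^-$ be the completions in which all remaining signs are $+$, respectively $-$.

\begin{proposition}\label{ends}
Let $N$ have standard type $\fc$ and let $c\in\C$. Suppose that all isotropic roots of $\Phi$ are supported on the block of value $c$, and that in this block all letters of kind $\gd$ precede those of kind $\gep$.
\begin{itemize}
\item[{\rm(a)}] If $c\ne0$, then $N$ has simple top and simple socle in $\cO_1$.
\item[{\rm(b)}] Let $c=0$, and let $N'$ have type $\fc'=(\nu',S',{\Phi'}^+)$ with $H(\fc')=H(\fc)$. If there is a non-zero morphism $N\to N'$, then $\nu^+\le Z$ for some completion $Z$ of $\nu'$. If there is a non-zero morphism $N'\to N$, then $Z\le\nu^-$ for some completion $Z$ of $\nu'$.
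\end{itemize}
\end{proposition}
\begin{proof}
Using a normal frame, Lemmas \ref{absorb} and \ref{topsoc} show that the socle is simple if $c\in\Lambda$, and that the top is simple if $-c\in\Lambda$. If $c\notin\hf\Z$, we can choose $\Lambda$ in either way, and (a) follows. Assume from now on that $c\in\hf\Z$.

Suppose $c\ge0$. Rearrange a normal frame so that each pair $[v]$ directly precedes the block of value $v-\hf$. By Lemma \ref{absorb} (a), $P(\be)$ is a quotient in $\cO_1$ of some $M_\gd(\gk)$. The latter is generated by its $\fg_0$-submodule $M_0(\gk+\frac M2\sum\gd_j)$. Each of the functors used in a move takes $\fg_0$-Verma modules to $\fg_0$-Verma modules. So we obtain a $\fg_0$-morphism
\begin{equation}\label{gen}
M_0(\eta)\to N,\qquad h(\eta)=H(\fc),
\end{equation}
whose image generates $N$ over $\fg$ in $\cO_1$.

Suppose $c\le0$. Use instead the negatives of the pairs and of the non-zero blocks of a normal frame, and place each $[v]$ directly after the block of value $v+\hf$. By Lemma \ref{absorb} (c), $P(\be)$ embeds in some $M_\gd(\gk)$. This is the highest term in a Verma flag of $\Ind_{\fg_0}^\fg M_0(\gk-\frac M2\sum\gd_j)$, so it is a submodule. As induction agrees with coinduction, we obtain a $\fg_0$-morphism
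\begin{equation}\label{cogen}
N\to M_0(\eta),\qquad h(\eta)=H(\fc),
\end{equation}
which is non-zero on every non-zero $\fg$-subobject.

If $c\ne0$, just one factor of a critical filtration has a $\fg_0$-component with $h=H(\fc)$. It is the factor in which all values have been moved away from zero. So \eqref{gen} shows that the top is simple when $c>0$, and \eqref{cogen} shows that the socle is simple when $c<0$. This completes the proof of (a).

Now let $c=0$, so that $h_j=\lfloor|\nu_j|\rfloor+M/2$. Suppose $\eta$ satisfies \eqref{ext}, and let $r_\ga$ be an admissible integral move supported in $\Psi$. Then $(\eta,\ga^\vee)$ is zero or has the sign of $(\nu,\ga^\vee)$. Hence such a move reflects $\eta^\Psi$, while integral moves in other sectors fix $\eta^\Psi$. It follows that the signs of $\eta^\Psi$ are given by $\nu^+$ in \eqref{gen} and by $\nu^-$ in \eqref{cogen}.

Let $Y$ be the sum of the $\fg_0$-block components of $N'$ with $h=H(\fc')$. We claim that $Y$ has a filtration with $\Psi$-extremal factors whose slopes satisfy \eqref{ext} for $\fc'$. For an induced module we use its Verma flag. The property is preserved by integral moves supported in $\Psi$, by Proposition \ref{convex} (b) and Lemma \ref{exact}. An integral move in another sector changes the factors only by $\ga$-finite modules, so it does not change the $\Psi$-parts of their slopes. The other moves are equivalences. This proves the claim.

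Compose the given morphism with \eqref{gen} or \eqref{cogen}. We get a non-zero morphism between $M_0(\eta)$ and one of the factors of $Y$, to which Proposition \ref{convex} (c) applies. Replacing each coordinate by its sign preserves the Bruhat order, and (b) follows.
\end{proof}

\section{Construction of highest weight vectors.}\label{s4}

In this Section we show that \eqref{crit} is sufficient. We say that $N$ has type $(\nu,S)$ if it has type $(\nu,S,\Phi^+)$ for some $\Phi^+$. The first Lemma adapts Verma's induction.

\begin{lemma}\label{verma}
Let $N$ have type $(\nu,S)$, and let $\gb$ be a positive integral root with $(\nu,\gb^\vee)\ge0$. Then $N$ has a subobject of type $(s_\gb\nu,s_\gb S)$ in $\cO_2$.
\end{lemma}
\begin{proof}
If a simple root $\ga$ lies in $\Phi$, then $s_\ga$ fixes $\nu$ and $S$, and in this proof we put $r_\ga N=N$. Then $r_\ga N$ always has type $(s_\ga\nu,s_\ga S)$. For integral $\ga$, it is $N\dn$, $N$ or $N\up$, according as $(\nu,\ga^\vee)$ is positive, zero or negative. This settles the case where $\gb$ is simple.

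Otherwise choose a simple $\ga$ with $(\gb,\ga^\vee)>0$. By induction on the height, applied to $s_\ga\gb$, the object $r_\ga N$ has a subobject $X$ of type $(s_\ga s_\gb\nu,s_\ga s_\gb S)$. We show that $r_\ga X\subseteq N$. This is clear if $\ga$ is not integral. Otherwise put $a=(\nu,\ga^\vee)$ and $a'=(s_\gb\nu,\ga^\vee)$, so that $a'\le a$. If $a'\le0\le a$, then $r_\ga X\subseteq X\subseteq r_\ga N\subseteq N$. If $a'>0$, then $r_\ga X=X\up\subseteq N\up\approx N$. If $a<0$, then $r_\ga X=X\dn\subseteq(N\up)\dn\subseteq N$.
\end{proof}

\begin{lemma}\label{shorten}
Let $N$ have standard type $(\nu,S,\Phi^+)$, and let $T\subseteq\Phi^+$ be an orthogonal set. Then $N$ has a subobject of type $(\nu-\gs(T),S\cup T)$.
\end{lemma}
\begin{proof}
We may assume $T\ne\emptyset$. Write each root in $T$ as $e-e'$ with $e$ preceding both $e'$ and $-e'$. Its {\it width} is the number of free letters of value $(\nu,e)$ strictly between $e$ and $e'$. Choose $\gc=e-e'\in T$ of least width. We use induction on $|T|$ and then on this width. If $\gc$ is simple, apply induction to $N_{-\gc}$.

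Otherwise we find an even root $\gb\in\Phi^+$ such that $s_\gb T\subseteq\Phi^+$, $(\gs(T),\gb^\vee)\ge0$, and $s_\gb\gc$ has smaller width than $\gc$. Suppose some letter $x\ne-e'$ contributes to the width. Take $\gb=e-x$ or $\gb=x-e'$, whichever is even. If $T$ contains a root $\pm(x-y)$, then $y$ is not between $e$ and $e'$, by the choice of $\gc$. So this root stays positive, and $\gb$ has the required properties.

The remaining possibility is that the value is zero and $-e'$ is the only such letter. Then $-e'$ is the last letter of the zero block. If no multiple of $e'$ were in $\Phi$, we could negate this letter in an adapted frame, and $\gc$ would be simple. So we may take for $\gb$ a positive multiple of $-e'$.

By induction $N$ has a subobject of type $(\nu-\gs(s_\gb T),S\cup s_\gb T)$. Now apply Lemma \ref{verma} to it.
\end{proof}

\noindent{\it Theorem \ref{main}: Proof of sufficiency.} Put $\nu=\gl-\gs(S)$ and $\nu'=\mu+\gs(S')$. By Lemmas \ref{shorten} and \ref{verma}, $M(\gl)$ has a subobject of type $(\nu',wS)$, where $w$ is a product of integral reflections with $w\nu=\nu'$.

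We next replace $wS$ by $S'$. Since $w\gl\equiv\gl\equiv\mu$ modulo $\Z\Delta$, we have
\begin{equation}\label{cong}
\gs(wS)\equiv\gs(S')\pmod{\Z\Delta}.
\end{equation}
So $wS$ and $S'$ have the same paired letters. Hence a signed permutation of the paired $\gd_j$ fixes $\nu'$ and takes $wS$ to $S'$, up to signs. It is a product of reflections in roots $e-e'$, where $e\ne\pm e'$ are paired letters of equal value, and of at most one sign change of a paired $\gd_j$ of value zero. The former reflections are integral and preserve \eqref{cong}. The sign change is an integral reflection if $M$ is odd. If $M$ is even it cannot occur, by \eqref{cong}, since $\gd_j\notin\Z\Delta$. Thus by Lemma \ref{verma}, $M(\gl)$ has a subobject of type $(\nu',S')$.

By Theorem \ref{types} (e), this subobject is represented by a torsion free module $X$ with $\chi(X)=\chi(\nu',S')$. The highest weight of $X$ is $\nu'-\gs(S')-\rho=\mu-\rho$. We obtain a non-zero map $M(\mu)\to X$, whose image has positive rank. The composite $M(\mu)\to M(\gl)$ is therefore non-zero in $\cO_2$, and Lemma \ref{hartogs} finishes the proof.\hfill$\Box$

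\section{The Bruhat order on sets of letters.}\label{s5}

In this Section we work in one sector. The group $W$ generated by its integral reflections has type A, B (or C) or D. In Type A it permutes a set of letters containing one of each pair $\pm e$, and we use only these letters. In the other cases we use all letters of the sector. A set of letters containing no pair $\pm e$ is identified with the sum of its elements.

We recall three facts. First, negation reverses the Bruhat order. Second, by Deodhar's criterion (\cite{BB} Theorem 2.6.1), $\nu'\le\nu$ if and only if the same inequality holds, at each threshold, for the sets of letters whose coefficients exceed that threshold. In Types B and D only positive thresholds are used. Third, for two sets of letters of the same size, $X'\le X$ if and only if
\begin{equation}\label{count}
|\{x\in X':x\preceq z\}|\le|\{x\in X:x\preceq z\}|\quad\mbox{for all letters }z,
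\end{equation}
and in Type D the following also holds (\cite{BB} Chapter 8, \cite{BKT} Proposition A.2).
\begin{itemize}
\item[(D)] Let $I=-I$ be an interval of letters. Suppose that each of $X,X'$ contains one of $\pm e$ for every $e\in I$, and that $X$ and $X'$ have equally many elements before $I$. Then the numbers of negative letters in $X\cap I$ and in $X'\cap I$ have the same parity.
\end{itemize}
If $X$ and $X'$ involve every coordinate, (D) just says that their total numbers of negative letters have the same parity.

\begin{lemma}\label{addrem}
Suppose $X'\le X$.
\begin{itemize}
\item[{\rm(a)}] If $y\in X$, $y'\in X'$ and $y'\preceq y$, then $X'\setminus\{y'\}\le X\setminus\{y\}$.
\item[{\rm(b)}] Let $\pm y\notin X$, $\pm y'\notin X'$ and $y\preceq y'$. If $X'\cup\{y'\}\not\le X\cup\{y\}$, then there is an interval $I=-I$ containing $y$ and $y'$, such that both enlarged sets contain one of $\pm e$ for every $e\in I$.
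\end{itemize}
\end{lemma}
\begin{proof}
In both cases the difference between the two sides of \eqref{count} does not decrease. So \eqref{count} persists, and any equality for the new sets was an equality for the old ones. In (a), an interval satisfying the hypotheses of (D) for the new sets contains neither $y$ nor $y'$, and (D) is inherited. In (b), suppose (D) fails for $I$. Equality holds in \eqref{count} at both ends of $I$, so $y$ and $y'$ are both before $I$, both after $I$, or both in $I$. In the first two cases (D) would fail for $X,X'$.
\end{proof}

We say that a real weight $Z$ is {\it aligned} with $\nu$ if $(Z,\ga^\vee)\ge0$ for all roots $\ga$ of $W$ with $(\nu,\ga^\vee)>0$.

\begin{lemma}\label{common}
Let $A,B$ be aligned with $\nu$, let $A',B'$ be aligned with $\nu'$, and suppose $A'\le A$ and $B'\le B$. Assume that, without violating these inequalities, no reflection fixing $\nu$ strictly lowers $A$ or $B$, and no reflection fixing $\nu'$ strictly raises $A'$ or $B'$. Then there is $w\in W$ such that
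\[wA=A',\qquad wB=B',\qquad wZ\le Z\ \mbox{ for all $Z$ aligned with }\nu.\]
\end{lemma}
\begin{proof}
Choose simple reflections $s_1,\dots,s_r$ of $W$ which in turn strictly lower $\nu$ to an antidominant weight. They weakly lower every $Z$ aligned with $\nu$. Put $x=s_r\cdots s_1$, $\pi_i(Z)=\min(Z,s_iZ)$ and $\pi=\pi_r\cdots\pi_1$. By the lifting property, $\pi A'\le xA$.

The weight $xA$ is conjugate to an antidominant weight under the stabilizer $W_J$ of $x\nu$, which is a standard parabolic subgroup. So $\pi A'$ is reached from $xA$ by a descending chain of reflections in $W_J$. Since $x^{-1}$ keeps the positive roots of $W_J$ positive, $x^{-1}\pi A'$ is reached from $A$ by a descending chain of reflections fixing $\nu$. It is aligned with $\nu$, and the lifting property gives $A'\le x^{-1}\pi A'$. By hypothesis the chain is empty. Thus $\pi A'=xA$, and similarly $\pi B'=xB$.

Let $\langle\,,\rangle$ be the Euclidean inner product. Applying $\pi_i$ to two weights strictly increases their inner product, unless it acts on both by the same $t_i\in\{1,s_i\}$. Hence $\langle A',B'\rangle\le\langle A,B\rangle$. The same argument for the negatives of all the weights gives the opposite inequality. So there is a common $t_i$ at each step. Put $w=t_1\cdots t_rx$. Then $wA=A'$ and $wB=B'$. For aligned $Z$, the lifting property gives $t_1\cdots t_r\,xZ\le s_1\cdots s_r\,xZ=Z$.
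\end{proof}

\section{Necessity of the condition.}\label{s6}

Let $\fc=(\nu,S,\Phi^+)$ and $\fc'=(\nu',S',{\Phi'}^+)$ be standard configurations for the same coset of weights. A {\it weak solution} is a pair of orthogonal sets $T\subseteq\Phi$, $T'\subseteq\Phi'$ such that
\begin{equation}\label{sol}
\nu'+\gs(T')\le\nu-\gs(T).
\end{equation}
It is a {\it solution} if all roots in $T$ and $T'$ are positive. A non-zero map between Verma modules is non-zero in $\cO_2$. So the following result, with $S=S'=\emptyset$, completes the proof of Theorem \ref{main}.

\begin{theorem}\label{nec}
If $N,N'$ have types $\fc,\fc'$ and $\phi:N'\to N$ is a non-zero morphism in $\cO_2$, then there is a solution.
\end{theorem}

The proof occupies the rest of this Section. We use induction on the total number of free letters.

\subsection{Reduction to one value.}
If neither $\Phi$ nor $\Phi'$ has isotropic roots, then $\nu'\le\nu$ by Theorem \ref{types} (d) and Proposition \ref{convex} (c).

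Let $\gc\in\Phi^+$ be an adjacent isotropic root. If $\phi$ maps into $N_{-\gc}$, we obtain a solution by adding $\gc$ to a solution for $\fc_{-\gc},\fc'$. Otherwise $\phi$ induces a non-zero morphism to $N_\gc$, and we obtain a weak solution by adding $-\gc$ to a solution for $\fc_\gc,\fc'$. Similarly for an adjacent isotropic root $\gc\in{\Phi'}^+$, either $\phi$ factors through $N'_\gc$ or it is non-zero on $N'_{-\gc}$. We may therefore assume the following.
\begin{itemize}
\item[($*$)] For each adjacent isotropic root $\gc$ of $\Phi^+$ (resp. ${\Phi'}^+$), there is a weak solution in which $-\gc\in T$ (resp. $-\gc\in T'$) and all other roots are positive.
\end{itemize}

Let $c\in\Lambda\cup\{0\}$, and let $F$ be one of the two kinds. Consider the letters of kind $F$ which are free with value in $c+\Z$, or paired with value in $c+\hf+\Z$. They are the same for $\fc$ and $\fc'$. Let $A_F$ (resp. $B_F$) consist of those whose value at $\nu-\gs(T)$ is greater than $c$ (resp. at least $c$). Define $A_F',B_F'$ in the same way from $\nu'+\gs(T')$. The value of a letter of kind $\gep$ is minus its coefficient. So by Deodhar's criterion, \eqref{sol} is equivalent to the conditions
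\begin{align}
A'_\gd\le A_\gd,\qquad A_\gep\le A'_\gep&\qquad\mbox{for all }c\in\Lambda\cup\{0\},\label{condA}\\
B'_\gd\le B_\gd,\qquad B_\gep\le B'_\gep&\qquad\mbox{for all }c\in\Lambda.\label{condB}
\end{align}
The conditions at $c$ involve only the roots of $T$ and $T'$ supported on the blocks of value $c$. So we may solve them separately for each $c$. A weak solution in ($*$) is positive at all values except that of $\gc$. If isotropic roots occur at two different values, we are done. Thus we may assume that they occur at just one value $c$, and it remains to solve the conditions at $c$.

\subsection{The case $c\ne0$.}
Each root under consideration is the difference of two letters of value $c$, which we call its {\it ends}. We use $e,f$ for ends of kind $\gd$ and $p,q,r$ for ends of kind $\gep$, with primes for $\fc'$. A root is {\it raising} or {\it lowering} according as it changes the values of its ends in \eqref{sol} to $c+\hf$ or to $c-\hf$. The positive roots are as follows.
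\[
\begin{array}{c|cc}
&\mbox{raising}&\mbox{lowering}\\\hline
\Phi^+&p-e\quad(p\prec e)&e-q\quad(e\prec q)\\
{\Phi'}^+&e'-p'\quad(e'\prec p')&q'-e'\quad(q'\prec e')
\end{array}
\]
Condition \eqref{condA} involves only raising roots, and \eqref{condB} only lowering roots. An {\it upper solution} is a pair $(U,U')$ of orthogonal sets of positive raising roots satisfying \eqref{condA} at $c$. A {\it lower solution} $(D,D')$ is defined likewise, using lowering roots and \eqref{condB}. We need one of each such that $U\cup D$ and $U'\cup D'$ are orthogonal sets. Equivalently we need $A_F\subseteq B_F$ and $A'_F\subseteq B'_F$ for both kinds.

\subsubsection{Existence of upper and lower solutions.}
Suppose first that all positive isotropic roots of $\Phi$ and $\Phi'$ are lowering. By Proposition \ref{ends} (a), applied to $c$ and to $-c$, the object $N$ has simple socle $L$ and $N'$ has simple top $L'$ in $\cO_1$. Both are composition factors of the image of $\phi$.

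For each factor of a critical filtration consider the number $|A_\gd|$ computed from its slope. By Proposition \ref{convex} (c), this slope is conjugate under the integral reflections to that of the socle of the factor. So the number depends only on the corresponding simple object of $\cO_1$. For $N$ it is minimal only on the bottom factor, which gives $L$. For $N'$ it is minimal only on the top factor, which gives $L'$. Therefore $L\cong L'$, this module has multiplicity one in both objects, and it is the image of $\phi$ in $\cO_1$. So $\phi$ induces a non-zero morphism from the top factor of $N'$ to the bottom factor of $N$. Proposition \ref{convex} (c) now gives a solution. The case where all positive isotropic roots are raising is the same, with maxima in place of minima.

In the remaining case there are adjacent roots of both sorts. The negative of a raising root is lowering, and conversely. So ($*$) provides an upper and a lower solution. It also shows that
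\begin{itemize}
\item[($**$)] for each adjacent raising root $\gc\in\Phi^+$ there is an upper solution in which $U$ uses neither end of $\gc$.
\end{itemize}

\subsubsection{Removing common ends.}
From now on we use only lower solutions with $|D|$ as small as possible. The conditions depend only on the sets of ends. Unless stated otherwise, we match the ends of the two kinds in $D$, and in $D'$, in increasing order. This keeps the roots positive.

We describe a procedure called {\it $\gd$-reduction}. A reflection which fixes $\nu$ and lowers $A_\gd$ or $B_\gd$ moves one end of a root of $U$ or $D$ away from the other end. The same holds in $\fc'$ for a reflection fixing $\nu'$ and raising $A'_\gd$ or $B'_\gd$. So the roots stay positive, and the ends of kind $\gep$ are unchanged. Apply such reflections as long as \eqref{condA} and \eqref{condB} allow, and then take $w$ from Lemma \ref{common}. If $A_\gd\subseteq B_\gd$, then also $A'_\gd\subseteq B'_\gd$, and the procedure {\it succeeds}.

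Otherwise choose $e\in A_\gd\setminus B_\gd$ and put $e'=we\in A'_\gd\setminus B'_\gd$. There are roots
\[p-e\in U,\qquad e-q\in D,\qquad e'-p'\in U',\qquad q'-e'\in D'.\]
The sets $A_\gd\setminus\{e\}$ and $B_\gd\cup\{e\}$ are aligned with $\nu$. Hence
\begin{equation}\label{drop}
A'_\gd\setminus\{e'\}\le A_\gd\setminus\{e\},\qquad B'_\gd\cup\{e'\}\le B_\gd\cup\{e\}.
\end{equation}
If $p\preceq p'$, delete the two raising roots. By \eqref{drop} and Lemma \ref{addrem} (a) we still have an upper solution, and we repeat the procedure. Otherwise
\begin{equation}\label{obs}
q'\prec e'\prec p'\prec p\prec e\prec q.
\end{equation}
As $|D|$ is minimal, the two lowering roots cannot be deleted. By \eqref{drop} the condition for the kind $\gep$ must fail. Let $I$ be the smallest interval of letters with $I=-I$ which contains $q$ and $q'$. By Lemma \ref{addrem} (b),
\begin{equation}\label{only}
\mbox{$q$ is the only end of kind $\gep$ of $D$ in $I$, and $q'$ is the only one of $D'$ in $I$.}
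\end{equation}
In this situation the procedure stops at an {\it obstruction}.

There is a mirror image procedure, {\it $\gep$-reduction}, obtained by interchanging the kinds and negating all letters. An obstruction to it gives roots $f-r\in D$ and $r'-f'\in D'$ such that
\begin{equation}\label{obs2}
f\prec r\prec r'\prec f',
\end{equation}
where $f,f'$ are the only ends of kind $\gd$ of $D,D'$ in the smallest interval $I'=-I'$ containing them. Neither procedure destroys the success of the other. So we are done if both succeed.

\subsubsection{Avoiding an obstruction.}
By symmetry we may assume that we have reached \eqref{obs} and \eqref{only}. Let $e_0$ be the first letter of kind $\gd$ after $p$ in the block of $\fc$. Then $e'\prec e_0\preceq e$, and $e_0$ is an end of an adjacent raising root.

Suppose $e_0\ne e$. Then $e_0$ is not an end of $D$, since its partner would lie between $e_0$ and $q$, contrary to \eqref{only}. By \eqref{drop} and Lemma \ref{addrem} (a), we still have a lower solution if we replace $e-q$ by $e_0-q$. So in all cases we may assume $e_0-q\in D$, and \eqref{only} still holds. By ($**$), choose a new upper solution in which $U$ does not use $e_0$.

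Now perform $\gd$-reduction with $\nu-\hf e_0$ in place of $\nu$. The sets $A_\gd$ and $B_\gd$ do not contain $e_0$, so they are aligned with this weight, and $e_0$ is never moved. Then perform $\gep$-reduction. During these steps we do not rematch the ends of $D$, but follow each root as its ends move apart. The ends of $D'$ are still matched in order.

The $\gd$-reduction succeeds. Indeed the ends of kind $\gep$ do not move, and intervals symmetric under negation are nested. So by \eqref{only} an obstruction would involve the root of $D$ with end $q$. The other end of this root is $e_0$, which is not in $A_\gd$.

Suppose that the $\gep$-reduction meets an obstruction \eqref{obs2}. Let $q'-e'$ be the $j$th root of $D'$ at the time of \eqref{obs}. At all later times the $j$th end of kind $\gep$ of $D'$ is $\preceq q'$, and its $j$th end of kind $\gd$ is $\succeq e'$. If $I'\subseteq I$, then by \eqref{only} the two roots in \eqref{obs2} arose from $e_0-q$ and $q'-e'$. This gives $r'\preceq q'\prec e_0=f$, contrary to \eqref{obs2}. If $I\subseteq I'$, then $e_0\in I'$, so $f=e_0$. Hence $r'\succ q'$, and $r'-f'$ comes after the $j$th root of $D'$. The $j$th end of kind $\gd$ of $D'$ is then $\succeq e'$ and $\prec f'$. So it lies in $I'$, which is again a contradiction. This completes the case $c\ne0$.

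\subsection{The case $c=0$.}
Here all letters named are positive and have value zero. If $Z$ is a completion, $Z_e$ denotes its sign at $e$. Let $F$ be a kind and let $E$ be the other kind. An {\it $F$-datum} consists of an orthogonal set $T_F\subseteq\Phi^+$ of roots $p-e$, an orthogonal set $T'_F\subseteq{\Phi'}^+$ of roots $e'-p'$, where $e,e'$ have kind $F$, and the following four completions.
\begin{itemize}
\item[(i)] In the sector of kind $F$, completions $A'\le A$ of $\nu'$ and $\nu$. Among the zeros of $\nu$, the sign of $A$ is $+$ exactly at the ends of $T_F$. The sign of $A'$ is $+$ at least at the ends of $T'_F$.
\item[(ii)] In the sector of kind $E$, completions $B'\le B$ of $\nu'$ and $\nu$. Among the zeros of $\nu'$, the sign of $B'$ is $-$ exactly at the ends of $T'_F$. The sign of $B$ is $-$ at least at the ends of $T_F$.
\end{itemize}

\begin{lemma}\label{data}
An $F$-datum exists for each kind $F$.
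\end{lemma}
\begin{proof}
The numbers $\lfloor|\nu_j|\rfloor$ do not change when a zero coordinate becomes $\pm\hf$. Since a weak solution exists, it follows that $H(\fc)=H(\fc')$ for both kinds. Suppose that kind $F$ comes first in the zero block of $\fc$, and kind $E$ comes first in that of $\fc'$. Then Proposition \ref{ends} (b) and its mirror image give an $F$-datum with $T_F=T'_F=\emptyset$, $A=\nu^-$ and $B'={\nu'}^+$.

Otherwise there is an adjacent root $p-e\in\Phi^+$ or $e'-p'\in{\Phi'}^+$. Take the corresponding weak solution in ($*$), and put $\nu_1=\nu-\gs(T)$ and $\nu_1'=\nu'+\gs(T')$. Let $T_F$ and $T'_F$ consist of the roots of $T$ and $T'$ having the forms $p-e$ and $e'-p'$. These roots are positive. Lemma \ref{common} gives $w$ with $w\nu_1=\nu_1'$ in the sector of kind $F$, such that $wZ\le Z$ for all $Z$ aligned with $\nu_1$. Then (i) holds with $A=\nu_1^-$ and $A'=wA$. The same argument for $-\nu_1\le-\nu_1'$ gives (ii), with $B'={\nu_1'}^+$.
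\end{proof}

Choose data for both kinds with the total number of roots as small as possible. In the sector of kind $F$ we have $A'\le A$ from the $F$-datum and $B'\le B$ from the $E$-datum. As far as these inequalities allow, lower $A,B$ by reflections fixing $\nu$, and raise $A',B'$ by reflections fixing $\nu'$. A transposition at worst moves one end of a root away from the other end. Any other reflection creates minus signs in $A$ or $B$, or plus signs in $A'$ or $B'$. For $B$ and $A'$ this is allowed by (i) and (ii). For $A$ and $B'$ it would let us delete a root, contrary to minimality. So we still have data, and we take $w$ from Lemma \ref{common}.

Call $e$ a {\it clash} if $A_e=+$ and $B_e=-$, and similarly for $A',B'$. We claim that there are no clashes. The element $w$ matches each $e$ with $A_e\ne B_e$ to a letter $e'=\pm we$ with $A'_{e'}\ne B'_{e'}$. Every completion of $\nu$ is aligned with $\nu$. So we may change the signs $A_e$ and $A'_{e'}$ together without losing $A'\le A$, and likewise for $B$.

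Suppose $we=-e'$. If $e$ is a clash, change $A_e$ to $-$ and $A'_{e'}$ to $+$. This deletes a root of $T_F$. If $e'$ is a clash, change $B_e$ to $-$ and $B'_{e'}$ to $+$. This deletes a root of $T'_E$.

Suppose $we=e'$ and both are clashes. If $e'$ is not an end of $T'_F$, change $A_e$ and $A'_{e'}$, deleting a root of $T_F$. If $e$ is not an end of $T_E$, change $B_e$ and $B'_{e'}$, deleting a root of $T'_E$. Otherwise there are roots
\[p-e\in T_F,\qquad e-q\in T_E,\qquad e'-p'\in T'_F,\qquad q'-e'\in T'_E.\]
If $e\preceq e'$, then $p\prec p'$. Change $A_e$ and $A'_{e'}$, and in part (ii) of the $F$-datum change the signs at $p$ and $p'$ to $+$. This preserves \eqref{count} and the parity condition, and deletes the first and third roots. If $e'\prec e$, then $q'\prec q$. Change $B_e$ and $B'_{e'}$, and in part (i) of the $E$-datum change the signs at $q$ and $q'$ to $-$. This deletes the other two roots. Each case contradicts minimality, and the claim is proved.

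Put $C=(A+B)/2$ and $C'=(A'+B')/2$. Then $C'=wC\le C$. Among the zeros of $\nu$, the weight $C$ is positive exactly at the ends of $T_F$. It is negative at the ends of $T_E$ and at $t_F$ further letters. Among the zeros of $\nu'$, the weight $C'$ is negative exactly at the ends of $T'_E$. It is positive at the ends of $T'_F$ and at $t'_F$ further letters. By Lemma \ref{addrem} (a) we may remove further letters in pairs, one from $C$ and one from $C'$. So we may assume that $t_F=0$ or $t'_F=0$.

Carry this out for both kinds. The steps for one kind do not move the ends of the other. Let $z_F$ and $z'_F$ be the numbers of letters of kind $F$ in the two zero blocks. As $C$ and $C'$ have equally many zero coordinates,
\[t_F-t'_F=z_F-z'_F-|T_\gep|-|T_\gd|+|T'_\gep|+|T'_\gd|.\]
Any weak solution gives $z_F-z'_F=|T|-|T'|$, which does not depend on $F$. Thus $t_\gep=t_\gd$ and $t'_\gep=t'_\gd$. Join the further letters of the two kinds into roots $\gep_i+\gd_j$, which are positive for every shuffle. Add these roots to $T_\gep\cup T_\gd$ and to $T'_\gep\cup T'_\gd$ respectively. We obtain positive orthogonal sets for which \eqref{condA} at $c=0$ is the inequality $C'\le C$. This completes the proof of Theorem \ref{nec}, and so of Theorem \ref{main}.\hfill$\Box$

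\section{Consequences and examples.}\label{s7}

Taking $S=S'=\emptyset$ in Theorem \ref{main}, we see that Verma's existence theorem survives at all atypical weights, although the maps need not be injective.

\begin{corollary}
If $\mu\le\gl$, then $\Hom_\fg(M(\mu),M(\gl))\ne0$ for every Borel subalgebra.
\end{corollary}

\begin{corollary}
Theorem \ref{main} also holds for $\fgl(m|n)$ with any Borel subalgebra.
\end{corollary}
\begin{proof}
Regard $\mathfrak l=\fgl(m|n)$ as the Levi subalgebra of $\fg=\osp(2m|2n)$ whose roots are the differences of positive letters. The weight $\zeta=\sum\gd_j-\sum\gep_i$ is a character of $\mathfrak l$, so we may add a generic multiple of $\zeta$ to both highest weights. Then all integral roots of $\fg$, and all isotropic roots orthogonal to $\gl$ or $\mu$, are roots of $\mathfrak l$. If $\gl-\mu$ lies in the root lattice of $\mathfrak l$, the highest weight vectors of weight $\mu-\rho$ in $M(\gl)$ are exactly those in the Verma module for $\mathfrak l$ from which it is induced.
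\end{proof}

\begin{example}\label{ex1}
Let $\fg=\osp(3|2)$ with simple roots $\gd-\gep$, $\gep$, and write $(b|a)=b\gd+a\gep$. Take $\gl=(\frac52|\frac52)$. The choice $S=\emptyset$ gives the four weights $\mu=(\pm\frac52|\pm\frac52)$. The only other choice is $S=\{\gd+\gep\}$, with $\gl-\gs(S)=(2|2)$. It gives two new weights $\mu=(\frac32|\pm\frac32)$. Thus $M(\gl)$ has highest weight vectors of exactly six weights. In particular there are non-zero maps
\[M(-\tfrac32|\tfrac32)\longrightarrow M(\tfrac32|\tfrac32)\longrightarrow M(\tfrac52|\tfrac52),\]
but there is no non-zero map from the first module to the last.
\end{example}

\begin{example}
The sets $S$ and $S'$ are needed even inside one Weyl group orbit. Let $\fg=\osp(5|4)$ with the distinguished Borel subalgebra, and list the $\gd$-coordinates first. Take
\[\gl=(\tfrac52,-\tfrac32\,|\,\tfrac32,\tfrac52),\qquad\mu=(\tfrac32,-\tfrac52\,|\,\tfrac52,\tfrac32).\]
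These weights are conjugate, and $\mu\not\le\gl$ because of the $\gep$-coordinates. However \eqref{crit} holds with $S=S'=\{\gd_1+\gep_2,\ \gd_2-\gep_1\}$.
\end{example}

\end{document}
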